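\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newenvironment{num}{\begin{enumerate}[\upshape (a)]}{\end{enumerate}}
\newenvironment{conds}{\begin{enumerate}[\upshape (i)]}{\end{enumerate}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\seq}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\eset}{\emptyset}
\newcommand{\real}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\G}{\Gamma}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
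\title[Imaginary cone and the twist conjecture]{Imaginary cone and the twist conjecture\\ for Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Coxeter group may have many non-conjugate Coxeter generating sets. This paper proves M\"uhlherr's twist conjecture: any two angle-compatible Coxeter generating sets of a finitely generated Coxeter group are related by a finite sequence of elementary twists. The twists can be chosen to preserve, up to conjugacy, every subset which the two generating sets have in common up to conjugacy. Combined with reductions of Howlett--M\"uhlherr and Marquis--M\"uhlherr, this solves the isomorphism problem for finitely generated Coxeter groups. It also shows that their automorphism groups are finitely generated. The proof uses the imaginary cone, a parity property of orbits of roots, and actions on trees.
\end{abstract}
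\maketitle

\section*{}
The root system of an irreducible Coxeter system of finite rank determines the simple roots up to sign and conjugacy \cite{HRT}. Dyer's work \cite{Dy} on the imaginary cone explains this for infinite groups. The closed imaginary cone contains the imaginary cones of all reflection subgroups and has no smaller non-zero closed invariant subcone. It is therefore intrinsic up to sign, and its dual is the closed Tits cone.

The situation is different if only the group $W$ is given. Brady, McCammond, M\"uhlherr and Neumann \cite{BMMN} found that new Coxeter generating sets, often with new Coxeter graphs, arise by \emph{elementary twists}, in which some of the generators are conjugated by the longest element of a finite parabolic subgroup. A twist preserves the conjugacy classes of the generators, and of the pairs of generators which generate finite groups. Two Coxeter generating sets for which these classes agree are called \emph{angle-compatible}. M\"uhlherr \cite{Mu} conjectured that angle-compatible Coxeter generating sets are always related by twists. By \cite{HM} and \cite{MM}, the isomorphism problem for Coxeter groups reduces to this conjecture.

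The main result of this paper (Theorem \ref{main}) is that the twist conjecture holds for all Coxeter groups of finite rank. It is proved in a stronger, relative form. The solution of the isomorphism problem (Corollary \ref{iso}) and the finite generation of $\Aut(W)$ (Corollary \ref{aut}) are consequences.

Earlier work established the conjecture under restrictions on the Coxeter graph. It was proved for skew-angled groups by M\"uhlherr and Weidmann \cite{MW}, for $2$-spherical groups by Caprace and M\"uhlherr \cite{CM}, for chordal groups by Ratcliffe and Tschantz \cite{RT}, and for groups without certain triangle subgroups by Weigel \cite{We}. Caprace and Przytycki \cite{CP} proved it for generating sets which admit no non-trivial twist. Huang and Przytycki \cite{HP} treated groups of type FC in which only twists of small rank occur. The proof here does not use these cases, but it borrows several ideas. Conjugacy is detected by choosing signs of roots coherently, as in \cite{HRT}, \cite{CM} and \cite{CP}. Splittings attached to two generating sets are compared by the method of Mihalik and Tschantz \cite{MT}; see also \cite{MRT}. A complexity is minimized over a twist class, as in \cite{MW} and \cite{HP}.

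The paper is arranged as follows. Section \ref{s1} fixes notation and states the theorem. Given angle-compatible generating sets $S$ and $R$, it attaches to $S$ a graph $\G_S$, whose edges are the pairs in $S$ conjugate to pairs in $R$. Progress is measured by the number of these edges. Section \ref{s2} uses the imaginary cone to show that $S$ is conjugate to $R$ once $\G_S$ is complete.

Section \ref{s3} contains the main new tool. It says that certain orbits of reflections meet certain inversion sets in an even number of elements. An odd intersection then forces a subgraph of $\G_S$ to be disconnected, and this produces a twist.

Section \ref{s4} considers a smallest subset of $S$ which generates a parabolic subgroup for $R$ and on which $\G_S$ is not complete. That subgroup acts on a tree in a very simple way. Section \ref{s5} shows that edges of the tree can be folded by twists of the whole of $S$. The imaginary cone is used there to prove that the subgroups along which one has to twist are finite. Section \ref{s6} completes the proof and gives the applications.

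\section{Coxeter generating sets and twists}\label{s1}

\subsection{}\label{basic}
A \emph{Coxeter generating set} of a group $W$ is a finite subset $S$ such that $(W,S)$ is a Coxeter system. Write $m_{st}$ for the order of $st$. For $K\seq S$, let $W_K$ be the subgroup generated by $K$, and let $K^{\perp}$ be the set of elements of $S\sm K$ which commute with all of $K$. The conjugates of the groups $W_K$ are the \emph{$S$-parabolic} subgroups. Call $K$ \emph{irreducible} if it is non-empty and its Coxeter graph is connected. Call it \emph{spherical} if $W_K$ is finite, and then let $w_K$ be the longest element of $W_K$.

Let $\Phi_S$ be the standard root system. Its simple roots $\Pi_S=\set{\al_s\mid s\in S}$ are linearly independent and satisfy $\pair{\al_s,\al_t}=-\cos(\pi/m_{st})$. The \emph{support} of a root $\bt$, or of the reflection $s_\bt$, is the set of $s\in S$ such that $\al_s$ occurs in $\bt$. One has $s_\bt\in W_K$ if and only if $\supp\bt\seq K$. Every irreducible subset is the support of some root. Put
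\[
N_S(w):=\set{s_\bt\mid \bt\in\Phi_S,\ \bt>0,\ w^{-1}\bt<0}.
\]
This set has $l(w)$ elements, and it meets $S$ if $w\neq1$. We use the following standard facts.
\begin{num}
\item The product of distinct reflections $s_\bt,s_\g$ has finite order if and only if $|\pair{\bt,\g}|<1$. In that case they lie in a finite parabolic subgroup of rank two (see \cite[2.9]{Dy}).
\item The non-zero coefficients of a positive root are at least $1$ (\cite{Br}). Hence, if $r$ is a reflection, $u\in S\sm\supp r$ and $ur$ has finite order, then $m_{us}<\infty$ for all $s\in\supp r$.
\item If $w=hw'$, where $h\in W_K$ and $w'$ is the shortest element of $W_Kw$, then $N_S(w)\cap W_K=N_S(h)$.
\item If a set of reflections generates $W$, then every reflection is conjugate to one of its elements (\cite[3.11]{Ref}).
\end{num}

\subsection{}\label{cone}
The \emph{imaginary cone} is $\mc Z_S:=W\mc K_S$, where
\[
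\mc K_S:=\set{z\in\real_{\geq0}\Pi_S\mid\pair{z,\al}\leq0\text{ for all }\al\in\Pi_S}.
\]
The imaginary cone of a reflection subgroup is defined in the same way from its canonical simple roots. The following results are in \cite[3.2, 4.5, 5.1, 6.3, 7.6]{Dy}. Part (c) goes back to Vinberg.
\begin{num}
\item $\mc Z_S$ is a convex cone in $\real_{\geq0}\Pi_S$, and it contains the imaginary cone of every reflection subgroup.
\item Enlarge the ambient space so that the form is non-singular. Then $\ol{\mc Z_S}$ and the closure of the Tits cone are dual cones. If $W$ is irreducible and infinite, then $\ol{\mc Z_S}$ is the only non-zero closed $W$-invariant convex cone in $\real_{\geq0}\Pi_S$.
\item Let $J\seq S$ be irreducible and $z\in\real_{\geq0}\Pi_J$. If the numbers $\pair{z,\al_j}$, for $j\in J$, are non-negative and not all zero, then $J$ is spherical.
\end{num}

\subsection{}\label{chambers}
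Fix from now on a Coxeter generating set $R$ of $W$, with set of reflections $T$. Elements of $W$ will also be called \emph{chambers}. For chambers $x,y$, let $D(x,y):=N_R(x)+N_R(y)$, where $+$ denotes symmetric difference. Thus, for $\bt\in\Phi_R$, one has $s_\bt\in D(x,y)$ if and only if $x^{-1}\bt$ and $y^{-1}\bt$ have opposite signs. Clearly
\[
D(x,y)+D(y,z)=D(x,z),\qquad D(wx,wy)=wD(x,y)w^{-1}.
\]
Say that a subset $K$ of $W$ \emph{bounds} $x$ if $x^{-1}Kx\seq R$. A single reflection $t$ bounds $x$ if and only if $D(x,tx)=\set t$.

\begin{lem}
\begin{num}
\item Let $\bt,\g\in\Phi_R$ satisfy $\bt\neq-\g$ and $\pair{\bt,\g}\leq-1$. There is a unique sign $\e=\e(\bt,\g)$ with $\e\cdot(\bt+\g)\in\mc Z_R$. It is symmetric and $W$-invariant, and it is the sign of $x^{-1}\bt$ for every chamber $x$ bounded by $s_\g$.
\item If $t$ bounds $x$ and $y$, then $tD(x,y)t=D(x,y)$, and $tr$ has finite order for all $r\in D(x,y)$.
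\item Let $Q\seq R$. If $K\seq W_Q$ is $W$-conjugate to a subset of $R$, then it is $W_Q$-conjugate to a subset of $Q$.
\end{num}
\end{lem}

\begin{proof}
The group $W'$ generated by $s_\bt$ and $s_\g$ is infinite dihedral. Hence $\set{\bt,\g}=\pm w\set{\bt',\g'}$, where $w\in W'$ and $\bt',\g'$ are the canonical simple roots of $W'$. Since $\pair{\bt',\g'}\leq-1$, the vector $\bt'+\g'$ is in the imaginary cone of $W'$. So $\e$ exists and is unique by \ref{cone}(a), and it is evidently symmetric and $W$-invariant. If $s_\g$ bounds $x$, then $x^{-1}\g$ is a simple root up to sign, and $x^{-1}\bt$ involves some other simple root. The corresponding coefficient of $x^{-1}(\bt+\g)$ has sign $\e$. This proves (a).

In (b), one has $tD(x,y)t=D(tx,ty)=\set t+D(x,y)+\set t$. If $tr$ has infinite order, the roots of $r$ and $t$ may be chosen as in (a), which shows that $r\notin D(x,y)$.

For (c), let $K$ bound $x$, and write $x=hx'$ with $h\in W_Q$ as in \ref{basic}(c). For $t\in K$ one gets $D(h,th)=D(x,tx)\cap W_Q=\set t$. So $h^{-1}Kh\seq R\cap W_Q=Q$.
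\end{proof}

\subsection{}\label{rank}
A Coxeter generating set $S$ of $W$ is \emph{angle-compatible} with $R$ if each spherical subset of $S$ with at most two elements is conjugate to a subset of $R$. This implies that $S\seq T$. Whenever $S\seq T$, the set of reflections of $(W,S)$ is $T$, by \ref{basic}(d).

\begin{lem} Let $S\seq T$ be a Coxeter generating set.
\begin{num}
\item Let $K$ be a subset of $S$ or of $R$, and suppose that $K$ lies in a subgroup $W'$ generated by $k$ reflections. Then $|K|\leq k$, and if equality holds then $W_K=W'$. In particular, $|S|=|R|$.
\item If $S$ is angle-compatible with $R$, then $R$ is angle-compatible with $S$.
\end{num}
\end{lem}

\begin{proof}
Work in the root system of the generating set which contains $K$. Let $E$ be the span of the roots of the $k$ reflections. The image of $w-1$ lies in $E$ for every $w\in W'$, so $\Pi_K\seq E$. If $|K|=k$, then $E=\real\Pi_K$, and the $k$ reflections lie in $W_K$. This proves (a).

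Let $Q\seq R$ be a spherical pair. By \ref{basic}(a) and (a), $W_Q$ is generated by a conjugate $K$ of a spherical pair in $S$. By Lemma \ref{chambers}(c), $K$ is conjugate to $Q$. This proves (b).
\end{proof}

\subsection{}\label{twists}
Let $S$ be angle-compatible with $R$. Let $J\seq S$ be irreducible and spherical, and suppose that
\[
S\sm(J\cup J^\perp)=A\,\dot\cup\,B,\qquad m_{ab}=\infty\text{ for all }a\in A,\ b\in B.
\]
The corresponding \emph{elementary twist along $J$} is the map $\tau\colon S\to W$ which conjugates the elements of $B$ by $w_J$ and fixes the others. The group $W$ is the amalgam of $W_{S\sm B}$ and $W_{S\sm A}$ over $W_{J\cup J^\perp}$, and $w_J$ normalizes the set $J\cup J^\perp$. So $\tau(S)$ is a Coxeter generating set, and it is angle-compatible with $R$ (see \cite{BMMN}). We allow $A$ or $B$ to be empty. Conjugation by an element of $S$ is then an elementary twist, and every conjugate of $S$ is reached by a sequence of such twists.

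Let $\G_S$ be the graph on $S$ in which two elements are joined if they bound a common chamber. All spherical pairs are edges, but there may be others. A \emph{clique} is a set of pairwise joined vertices. Call $\tau$ \emph{admissible} if no edge of $\G_S$ joins $A$ to $B$. In that case define, for each clique $K$,
\[
K^\tau:=\begin{cases}K,&\text{if }K\cap B=\eset,\\ w_JKw_J,&\text{otherwise.}\end{cases}
\]

\begin{lem} Let $\tau$ be admissible.
\begin{num}
\item The map $K\mapsto K^\tau$ is an injection from cliques of $\G_S$ to cliques of $\G_{\tau(S)}$. For $u\in S\sm J$, one has $u\in K$ if and only if $\tau(u)\in K^\tau$.
\item If $\G_S$ and $\G_{\tau(S)}$ have equally many edges, this map is a bijection. If also $J\seq P\seq S$, it matches the cliques in $P$ with those in $\tau(P)$.
\end{num}
\end{lem}

\begin{proof}
A clique which meets $B$ lies in $B\cup J\cup J^\perp$, and (a) follows. In (b), every edge of $\G_{\tau(S)}$ comes from an edge of $\G_S$, so none joins $A$ to $\tau(B)$. The inverse twist is therefore admissible, and it provides the inverse map. The last assertion holds because $w_J$ normalizes $J$.
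\end{proof}

\subsection{}\label{main}
The main result may now be stated. Its proof ends in \ref{end}.

\begin{thm}
Let $S$ and $R$ be angle-compatible Coxeter generating sets of $W$. Then a finite sequence of admissible elementary twists carries $S$ to $R$.
\end{thm}

\begin{rem}
Without the word ``admissible'', this is the twist conjecture. With it, every subset of $S$ which is conjugate to a subset of $R$ has a conjugate in each of the intermediate generating sets.
\end{rem}

\section{Generating sets with complete graph}\label{s2}

\subsection{}\label{signs}
In \ref{signs}--\ref{complete}, $S$ is angle-compatible with $R$ and $\G_S$ is complete.

\begin{lem}
There are roots $\g_s\in\Phi_R$, for $s\in S$, such that $s_{\g_s}=s$ and $\pair{\g_s,\g_t}=-\cos(\pi/m_{st})$ for all $s,t\in S$.
\end{lem}

\begin{proof}
Each pair in $S$ is conjugate to a pair in $R$, so the formula holds up to sign for any choice of the roots. The signs can be corrected on the whole Coxeter graph of $S$ if they can be corrected on each chordless cycle of it, since such cycles span the cycle space.

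Suppose that this fails for a chordless cycle $s_1,\dots,s_n$, where $n\geq3$. Extend the indexing periodically to $\mathbb Z$. We can then choose roots $\g_i\in\Phi_R$ for the $s_i$ with
\[
\g_{i+n}=-\g_i,\qquad 2\pair{\g_i,\g_{i+1}}=-d_i,\qquad d_i:=2\cos(\pi/m_{s_is_{i+1}})\in[1,2].
\]
Let $d:=d_1\cdots d_n$. For $0<j-i<n$, put
\[
\bt_{ij}:=s_{j-1}\cdots s_{i+1}\g_i=\g_i+d_i\g_{i+1}+\dots+d_i\cdots d_{j-2}\g_{j-1}.
\]
The reflection in $\bt_{ij}$ differs from $s_j$, and
\begin{equation}\label{products}
2\pair{\bt_{ij},\g_j}=\begin{cases}-d/(d_jd_{j+1}),&\text{if }j-i=n-2,\\ d_j-d/d_j,&\text{if }j-i=n-1.\end{cases}
\end{equation}

If $j-i=n-1$, the same computation in $\Phi_S$ gives $-d_j-d/d_j\leq-2$. So the product of the two reflections has infinite order, and $|d_j-d/d_j|\geq2$. As $d_j\leq2$, it follows that $d/d_j\geq2+d_j$ for all $j$. Apply this to the larger of $d_j,d_{j+1}$ and divide by the smaller, to get $d/(d_jd_{j+1})\geq2$. Both values in \eqref{products} are therefore at most $-2$. In both cases Lemma \ref{chambers}(a) defines a sign
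\[
\e_{ij}:=\e(\bt_{ij},\g_j)=\e(\g_i,s_{i+1}\cdots s_{j-1}\g_j).
\]

Let $j-i=n-2$. Then $\e_{i,j+1}=\e(\bt_{ij},s_j\g_{j+1})$. The reflections $s_j$ and $s_js_{j+1}s_j$ bound a common chamber $x$. Hence $\e_{i,j+1}$ and $\e_{ij}$ are both equal to the sign of $x^{-1}\bt_{ij}$. In the same way, the second formula for $\e_{ij}$ gives $\e_{i-1,j}=\e_{ij}$. So $\e_{i,i+n-2}$ is independent of $i$. But it changes sign when $i$ is increased by $n$, which is a contradiction.
\end{proof}

\subsection{}\label{complete}
Given the lemma, the next result follows from the conjugacy theorem for root bases in \cite{HRT}. We derive it from \ref{cone}.

\begin{prop}
If $\G_S$ is complete, then $S$ is conjugate to $R$.
\end{prop}

\begin{proof}
By Lemma \ref{rank}(a) and its proof, the $\g_s$ form a basis of $\real\Pi_R$. So $\al_s\mapsto\g_s$ identifies $\Phi_S$ with $\Phi_R$. The irreducible components depend only on the root system, so assume that $W$ is irreducible. For finite $W$, it is classical that all simple systems are conjugate.

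If $W$ is infinite, it has an infinite dihedral reflection subgroup (\cite[Proposition 3.13]{HRT}). Apply Lemma \ref{chambers}(a) to both simple systems. After replacing all the $\g_s$ by their negatives if necessary, we obtain $\mc Z_S\cap\mc Z_R\neq0$. By \ref{cone}(b), the cone $\ol{\mc Z_S}\cap\ol{\mc Z_R}$ equals both $\ol{\mc Z_S}$ and $\ol{\mc Z_R}$. The two Tits cones thus have the same closure, and being convex they have the same interior. An interior point of the fundamental chamber for $S$ therefore lies in a $W$-translate of the fundamental chamber for $R$. Hence the two positive systems are conjugate, and so are $S$ and $R$.
\end{proof}

\subsection{}\label{cliques}
Now let $S$ be any Coxeter generating set angle-compatible with $R$.

\begin{cor}
If a clique $K$ of $\G_S$ generates $xW_Yx^{-1}$, where $Y\seq R$, then $K=cYc^{-1}$ for some $c\in xW_Y$.
\end{cor}

\begin{proof}
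By Lemma \ref{chambers}(c), Proposition \ref{complete} applies to the Coxeter generating sets $x^{-1}Kx$ and $Y$ of $W_Y$.
\end{proof}

\section{A parity property of orbits of roots}\label{s3}

\subsection{}\label{parity}
From now on, roots and supports refer to $S$, while chambers and the sets $D(x,y)$ continue to refer to $R$. The two are related by
\begin{equation}\label{DN}
D(c,gc)=N_S(g)\qquad\text{if $K\seq S$ bounds $c$ and $g\in W_K$.}
\end{equation}

Let $J\seq S$ be irreducible and let $U\seq S\sm(J\cup J^\perp)$. Let $\theta$ be a positive root such that
\begin{conds}
\item $J\seq\supp\theta$;
\item $\pair{\theta,\al_u}<0$ for all $u\in U$.
\end{conds}
Note that (ii) follows from (i) for those $u$ which are not in $\supp\theta$. Let $X$ be the set of reflections $s_{x\theta}$, with $x\in W_U$, whose support is a clique of $\G_S$. Define an equivalence relation on chambers by
\[
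y\equiv y'\iff|X\cap D(y,y')|\text{ is even.}
\]

\begin{lem}
\begin{num}
\item For $x\in W_U$, the support of $x\theta$ consists of $\supp\theta$ and the letters in a reduced expression for $x$.
\item If some $u\in U$ bounds both $y$ and $y'$, then $y\equiv y'$.
\item If $U$ is connected in $\G_S$, then all chambers bounded by at least one element of $U$ are equivalent.
\end{num}
\end{lem}

\begin{proof}
By (ii), $\theta$ has negative inner product with every positive root of $W_U$. So when the letters of a reduced expression are applied to $\theta$ in turn, each adds a positive multiple of its simple root. This proves (a).

For (b), we show that conjugation by $u$ is a fixed point free involution of the finite set $X\cap D(y,y')$. Let $r=s_{x\theta}$ be in this set. By Lemma \ref{chambers}(b), $uru\in D(y,y')$ and $ur$ has finite order. By \ref{basic}(b), $\supp r\cup\set u$ is a clique. It contains the support of $uru=s_{ux\theta}$, so $uru\in X$. Further, $r\neq u$ since $J\seq\supp r$, and $\pair{x\theta,\al_u}=\pair{\theta,x^{-1}\al_u}\neq0$. Hence $uru\neq r$.

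Part (c) follows from (b), because the ends of an edge of $\G_S$ bound a common chamber.
\end{proof}

\section{The tree of a minimal parabolic subgroup}\label{s4}

\subsection{}\label{choice}
We begin the proof of Theorem \ref{main}. Consider the generating sets obtained from the given one by admissible twists. Let $\mc S$ consist of those $S$ among them for which $\G_S$ has the largest number of edges. By Lemma \ref{twists}(a), $\mc S$ is closed under admissible twists, so Lemma \ref{twists}(b) applies to all such twists. If $\G_S$ is complete for $S\in\mc S$, the theorem follows from Proposition \ref{complete}. Assume until \ref{end} that it is not complete.

Choose $S\in\mc S$ and $P\seq S$, with $|P|$ as small as possible, such that $W_P$ is $R$-parabolic and $P$ is not a clique. Replacing $R$ by a conjugate, assume that
\[
G:=W_P=W_Q,\qquad Q\seq R.
\]
Give $P$ the graph structure induced from $\G_S$. Join two elements of $Q$ if they form a pair conjugate to a pair in $S$. By Lemma \ref{rank}(b), all spherical pairs in $Q$ are edges. By Lemma \ref{chambers}(c), applied to $R$ and to $S$, each vertex or edge of either graph is $G$-conjugate to one of the other.

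Let $\mc P$ be the set of pairs obtained from $(S,P)$ by repeated steps $(S,P)\mapsto(\tau(S),\tau(P))$, where $\tau$ is an admissible twist along a subset of $P$. These steps change neither $G$ nor the graph on $Q$. Every member of $\mc P$ has the minimality property required of $(S,P)$. The maximal cliques of $P$ will be called \emph{blocks}.

\subsection{}\label{trees}
A \emph{separator} of a graph is a set of vertices, possibly empty, whose removal leaves at least two components. A \emph{decomposition} of the graph $Q$ is a finite tree with a subset of $Q$, called a \emph{bag}, at each node. Every vertex and edge of $Q$ is required to lie in a bag, and the bags containing a given vertex are required to form a subtree. It follows that every clique lies in a bag. The intersection of two adjacent bags is called an \emph{overlap}.

The Coxeter presentation shows that $G$ is the product of the groups generated by the bags, amalgamated along those generated by the overlaps. So $G$ acts without inversion on the associated Bass--Serre tree \cite{Se}. Its vertices and edges are the cosets $gW_Y$, where $Y$ is a bag or an overlap, each labelled by the corresponding node or edge of the decomposition. We regard them as sets of chambers, so that an edge is contained in both of its ends. The same definitions apply to $P$. Write $G_v$ and $G_e$ for stabilizers. The following observation is due to Mihalik and Tschantz \cite{MT}.

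\begin{lem} Consider the tree of a decomposition of $P$ or $Q$. Let $K$ be a subset of either $P$ or $Q$, with its induced graph structure.
\begin{num}
\item Let $e$ be an edge of the tree. If on each side of $e$ there is a vertex fixed by an element of $K\sm G_e$, then $K\cap G_e$ is a separator of $K$.
\item If $W_K$ fixes no vertex, then such an edge $e$ exists.
\end{num}
\end{lem}

\begin{proof}
Each element of $K$ has a non-empty fixed subtree. The fixed subtrees of two joined elements meet, since the pair is $G$-conjugate to a pair in a bag. The fixed subtree of an element of $K\sm G_e$ lies on one side of $e$, and (a) follows. Finitely many subtrees which meet pairwise have a common vertex. So in (b), two of the fixed subtrees are disjoint, and any edge between them will do.
\end{proof}

\subsection{}\label{structure}Let $k$ be the least cardinality of a separator of $P$.

\begin{prop}
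The least cardinality of a separator of $Q$ is also $k$. There is a decomposition of $Q$ whose tree $\mc T$ has the following properties for all $(S,P)\in\mc P$.
\begin{num}
\item Each edge stabilizer is generated by $k$ reflections.
\item Each block $L$ has more than $k$ elements and fixes a unique vertex $v_L$. The stabilizer of $v_L$ is $W_L$, and $L$ bounds some chamber $c_L\in v_L$.
\item Each vertex stabilizer is conjugate to $W_L$ for some block $L$.
\end{num}
\end{prop}

\begin{proof}
A separator $C$ of either graph gives a decomposition with two bags and overlap $C$, and $G$ fixes no vertex of its tree. By Lemma \ref{trees}, the other graph has a separator $C'$ contained in a conjugate of $W_C$. By Lemma \ref{rank}(a), $|C'|\leq|C|$. This proves the first assertion. It also shows that if $|C|=k$, then $W_C$ and $W_{C'}$ are conjugate. So the separators of $P$ of size $k$ are cliques, by minimality of $P$, and those of $Q$ are cliques by Corollary \ref{cliques}.

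Next, we claim that each of the two graphs has a decomposition such that
\begin{conds}
\item the overlaps are separators of size $k$, and the bags have more than $k$ elements;
\item no bag has a separator with at most $k$ elements.
\end{conds}
The decomposition with one bag satisfies (i). Suppose that (i) holds and that a bag $Y$ has a separator $C$ with $|C|\leq k$. Write $Y=Y_1\cup Y_2$, where $Y_1\cap Y_2=C$, neither $Y_i$ equals $C$, and no edge joins $Y_1\sm C$ to $Y_2\sm C$. Each overlap at $Y$ is a clique, so it lies in $Y_1$ or $Y_2$. We may therefore replace $Y$ by two adjacent bags $Y_1,Y_2$. Then $C$ separates the whole graph, so $|C|=k$ and (i) still holds. The sum of $|Y|-k$ over all bags is unchanged, so the process ends. This proves the claim.

Let $\mc T$ and $\mc T'$ be the trees so obtained from $Q$ and $P$ respectively. The first depends only on the graph $Q$, and it satisfies (a). By (ii) and Lemmas \ref{trees} and \ref{rank}(a), each vertex stabilizer of either tree fixes a vertex of the other. By (i) and Lemma \ref{rank}(a), it fixes no edge of either tree. Hence the two trees have the same vertex stabilizers.

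In particular, each bag of $P$ generates an $R$-parabolic subgroup. It is a proper subset of $P$ by (ii), so it is a clique. Every clique lies in a bag, and no bag contains another by (i). The bags of $P$ are therefore exactly the blocks. Now (b) and (c) follow, the existence of $c_L$ being given by Corollary \ref{cliques}.
\end{proof}

\subsection{}\label{hull}
For $(S,P)\in\mc P$, let $H$ be the smallest subtree of $\mc T$ which contains all the vertices $v_L$. It is finite, and it has at least one edge because $P$ has at least two blocks. For a vertex or edge $z$ of $H$, put $P_z:=P\cap G_z$.

\begin{lem}
\begin{num}
\item For each edge $e$ of $H$, one has $|P_e|=k$ and $G_e=W_{P_e}$.
\item Suppose that for each block $L$, the edges of $H$ at $v_L$ lie in distinct $W_L$-orbits. Then every vertex of $H$ is of the form $v_L$.
\end{num}
\end{lem}

\begin{proof}
By Lemma \ref{rank}(a), $|P_e|\leq k$. There is a vertex $v_L$ on each side of $e$, and $|L|>k$. So $P_e$ is a separator of $P$, by Lemma \ref{trees}(a). Thus $|P_e|=k$, and (a) follows from Lemma \ref{rank}(a).

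Let $v$ be a vertex of $H$ which is not of the form $v_L$. By Proposition \ref{structure}(c), and Lemma \ref{chambers}(c) applied to $S$, the set $P_v$ is conjugate to a subset of a block. So it is a clique, and lies in some block $L$. It fixes both $v$ and $v_L$, hence an edge, and so $|P_v|\leq k$. Therefore $P_v=P_e$ for each edge $e$ of $H$ at $v$.

Under the hypothesis of (b), the edges of $H$ at any vertex $v$ thus lie in distinct $W_{P_v}$-orbits. Form the graph whose vertices and edges are the pairs $(gW_{P_z},z)$, where $g\in G$ and $z$ is a vertex or edge of $H$. It is connected, because $H$ is connected and the sets $P_v$ together generate $G$. The map $(gW_{P_z},z)\mapsto gz$ to $\mc T$ is locally injective, by (a) and the statement about orbits. A locally injective map from a connected graph to a tree is injective. So $G_v=W_{P_v}$, and hence $|P_v|>k$, for every vertex $v$ of $H$. This proves (b).
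\end{proof}

\section{Sliding edges}\label{s5}

This section plays the role of Stallings' folds \cite{St}. The difficulty is that a twist of $P$ need not extend to a twist of $S$. Throughout, we consider only those $(S,P)\in\mc P$ for which $H$ has the \emph{least possible number of edges}. Fix a block $M$ and a chamber $c=c_M\in v_M$ bounded by $M$.

\subsection{}\label{free}
An edge $e$ of $\mc T$ at $v_M=W_Mc$ is a set of the form $g_eW_Cc$, where $C\seq M$, $g_e\in W_M$, and $g_e$ is the shortest element of $g_eW_C$. Put
\[
N_e:=N_S(g_e)=D(c,g_ec)\seq W_M.
\]
No element of $N_e$ fixes $e$. One has $N_e\seq N_S(g)$ for all $g\in g_eW_C$, and $N_e=\eset$ if and only if $c\in e$.

Let $J\seq M$ be irreducible, and let $H^J$ be the subtree of $H$ fixed by $W_J$. It contains $v_M$. The components which remain when the vertices of $H^J$ are deleted from $H$ will be called \emph{$J$-branches}. Each is attached to $H^J$ by a unique edge $f$, its \emph{stem}. Let $P(f)$ be the set of $u\in P$ such that $v_L$ is in this branch for all blocks $L$ containing $u$.

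If $v_L$ is in the branch, then $L$ meets $P(f)$, since $\eset\neq L\sm P_f\seq P(f)$. On the other hand, $P(f)$ is disjoint from $M$. It is also disjoint from $J^\perp$, because for $u\in P\cap J^\perp$ the clique $J\cup\set u$ lies in a block whose vertex is in $H^J$.

Let $\G^J$ be the graph on $S\sm(J\cup J^\perp)$ in which two elements are joined if they are joined in $\G_S$ or lie in the same set $P(f)$. If $e$ is an edge of $H$ at $v_M$ not fixed by $W_J$, then $e$ is a stem. Let $B(J,e)$ be the component of $\G^J$ which contains $P(e)$. We say that $J$ is \emph{free} for $e$ if $B(J,e)\cap M=\eset$. Thus freeness includes the conditions that $J$ is irreducible and does not fix $e$.

\begin{lem} Let $e$ be a stem at $v_M$, and let $U$ be a connected subset of $\G^J$ which meets $P(e)$. Let $\theta$ be a positive root with $J\seq\supp\theta\seq M$.
\begin{num}
\item If $U\cap M=\set a$, then $s_\theta\in N_e$ if and only if $s_{a\theta}\in N_e$.
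\item If $U\cap M=\eset$ and $U$ meets $P(f)$ for some stem $f$ containing $c$, then $s_\theta\notin N_e$.
\end{num}
\end{lem}

\begin{proof}
In (a) we may assume that $\pair{\theta,\al_a}<0$, since $\theta$ and $a\theta$ can be interchanged and there is nothing to prove if they are equal. Then \ref{parity}(i)--(ii) hold in both cases. Define $X$ and $\equiv$ as there.

We claim that no $r\in X$ fixes a vertex of a $J$-branch. Otherwise $r\in G$, so $\supp r$ is a clique in $P$ which contains $J$. Hence $r$ also fixes a vertex of $H^J$, and therefore the stem $f'$ of the branch. By Lemma \ref{hull}(a), $J\seq\supp r\seq P_{f'}$. This is impossible for a stem.

If two chambers $y,y'$ lie in a vertex $v$, then $D(y,y')\seq G_v$. Adjacent vertices have chambers in common. So the claim shows that all chambers lying in vertices of the branch with stem $f'$ are equivalent. They include the chambers of $f'$ and, for each $u\in P(f')$, a chamber $c_L$ bounded by $u$. Together with Lemma \ref{parity}(b), this shows that all chambers bounded by some element of $U$ are equivalent to each other and to $g_ec$. In both (a) and (b) it follows that $c\equiv g_ec$. That is, $|X\cap N_e|$ is even.

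Finally, $N_e\seq W_M$. By Lemma \ref{parity}(a), $X\cap W_M$ is $\set{s_\theta,s_{a\theta}}$ in case (a) and $\set{s_\theta}$ in case (b).
\end{proof}

\subsection{}\label{key}
The next proposition supplies the sets along which we shall twist.

\begin{prop}
Let $e$ be an edge of $H$ at $v_M$, and let $t\in N_e\cap M$. There is a spherical set $J\seq M$ which contains $t$, is free for $e$, and has the following properties.
\begin{num}
\item Write $g_e=hg'$, where $h\in W_J$ and $g'$ is the shortest element of $W_Jg_e$. Then $h\in W_{J\sm\set t}w_J$. In particular, $N_e$ contains every reflection with support $J$.
\item If $I\seq M$ contains $t$ and is free for $e$, then $J\seq I$.
\end{num}
\end{prop}

\begin{proof}
Put $J_0:=\set t$, and recall that $t$ does not fix $e$. If $J_i$ is not free for $e$, choose a path in $\G^{J_i}$ which starts in $P(e)$ and meets $M$ exactly in its last vertex $a_{i+1}$. Put $J_{i+1}:=J_i\cup\set{a_{i+1}}$. This set is irreducible and larger than $J_i$. The process ends with a set $J=J_n$ which is free for $e$.

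To prove (b), suppose inductively that $J_i\seq I$. Then $I^\perp\seq J_i^\perp$, and each $J_i$-branch lies in an $I$-branch. If $a_{i+1}$ were not in $I$, the chosen path would be a path in $\G^I$ from $P(e)$ to $M$, contrary to the freeness of $I$. So $J_{i+1}\seq I$.

Let $K:=J\sm\set t=\set{a_1,\dots,a_n}$, and let $O:=W_K\al_t$, which is a set of positive roots. We show that
\begin{equation}\label{orbit}
s_\theta\in N_e\quad\text{for all }\theta\in O.
\end{equation}
Call $\theta\in O$ dominant if $\pair{\theta,\al_a}\geq0$ for all $a\in K$. If $\theta$ is not dominant, take the least $j$ with $\pair{\theta,\al_{a_j}}<0$, and put $\theta^+:=a_j\theta$. Then $J_{j-1}\seq\supp\theta$. Indeed $t\in\supp\theta$, and the first $a_i$ missing from $\supp\theta$ satisfies $\pair{\theta,\al_{a_i}}<0$, because $a_i\notin J_{i-1}^\perp$. By Lemma \ref{free}(a), applied to $J_{j-1}$, one has $s_\theta\in N_e$ if and only if $s_{\theta^+}\in N_e$.

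The operation $\theta\mapsto\theta^+$ increases the sum of the coefficients, and $N_e$ is finite. So its iteration, starting from $\al_t$, ends at a dominant $\theta^*\in O$ with $s_{\theta^*}\in N_e$. Hence $O$ lies in the Tits cone of $W_K$. The iteration therefore ends from every starting point in $O$ (see \cite[11.1]{Dy}), and it ends at $\theta^*$, the only dominant element of the orbit. This proves \eqref{orbit}.

In particular, $O$ is finite. The vector $z:=\sum_{\theta\in O}\theta$ is a non-zero element of $\real_{\geq0}\Pi_J$ orthogonal to $\Pi_K$. By \eqref{orbit}, $g_e^{-1}z$ is a sum of negative roots, so $z\notin\mc K_S$ by \ref{cone}(a). But $\pair{z,\al_s}\leq0$ for all $s\in S\sm\set t$. Hence $\pair{z,\al_t}>0$, and $J$ is spherical by \ref{cone}(c).

Finally, let $yh$, with $y\in W_K$, be the longest element of $W_Kh$. Then $K\seq N_S(yh)$. Also $(yh)^{-1}\al_t\in h^{-1}O$ is negative, by \eqref{orbit} and \ref{basic}(c). So $yh=w_J$. Thus $h^{-1}=w_Jy$ makes negative every positive root of $W_J$ whose support contains $t$. This proves (a).
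\end{proof}

\subsection{}\label{slides}
Let $e$ be an edge of $H$ at $v_M$. Suppose that $J\seq M$ is spherical and free for $e$, and that $N_e$ contains a reflection with support $J$. The twist $\tau$ along $J$ with $B=B(J,e)$ is admissible, and it fixes $M$ pointwise. Call it the \emph{slide of $e$ along $J$}.

Let $H^\tau$ be the tree attached to $(\tau(S),\tau(P))$ in \ref{hull}. Each set $P(f)$ is either contained in $B$ or disjoint from it. Define a map of graphs $\phi\colon H\to\mc T$ as follows. On a branch with $P(f)\seq B$, and on its stem $f$, the map is given by $w_J$. Elsewhere it is the identity. Thus $\phi(e)=w_Je$.

\begin{lem}
\begin{num}
\item $\phi$ is an isomorphism $H\to H^\tau$, and $\phi(v_L)=v_{L^\tau}$ for all blocks $L$.
\item $\phi$ fixes each edge of $H$ at $v_M$ which contains $c$.
\item If $J\seq I\seq M$ and $I$ is free for $e$, then after the slide $I$ is free for $\phi(e)$.
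\end{num}
\end{lem}

\begin{proof}
If $v_L\in H^J$, then $w_J$ fixes $v_L$. If $v_L$ is in the branch with stem $f$, then $L$ meets $P(f)$, so $L$ meets $B$ exactly when $P(f)\seq B$. In all cases, $\phi(v_L)=v_{L^\tau}$. The image of $\phi$ is connected, and therefore contains $H^\tau$. Since $H^\tau$ has at least as many edges as $H$, (a) follows.

An edge $f$ as in (b) is either in $H^J$ or is a stem. In the second case, $P(f)\cap B=\eset$ by Lemma \ref{free}(b). This proves (b).

In (c), $\phi$ moves each vertex and edge by an element of $W_I$. So it matches the $I$-branches of $H$ with those of $H^\tau$. Likewise, $u\in S$ centralizes $W_I$ if and only if $\tau(u)$ does. By (a) and Lemma \ref{twists}, $\tau$ carries each set $P(f)$ to the set attached to $\phi(f)$, and it is an isomorphism between the two graphs $\G^I$. This proves (c).
\end{proof}

By (a), the standing assumption of this section still holds after a slide. We may therefore perform slides in succession, following the edges of $H$ by means of the maps $\phi$.

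\subsection{}\label{normal}
A slide can increase $l(g_e)$. Nevertheless, the following holds.

\begin{prop}
Every edge $e$ of $H$ at $v_M$ can be carried, by finitely many slides of that edge, to an edge which contains $c$.
\end{prop}

\begin{proof}
We first prove the following statement by induction on $|I|$.

\smallskip\noindent
$(*)$ \emph{If $I\seq M$ is spherical and free for $e$, then slides along subsets of $I$ carry $e$ to an edge $e'$ with $N_{e'}\cap W_I=\eset$.}
\smallskip

Observe that $g_{e'}$ is then the shortest element of the double coset $W_Ig_eW_C$, where $C$ is as in \ref{free}. So $l(g_{e'})<l(g_e)$, unless $N_e\cap W_I$ was already empty.

If $N_e\cap W_I\neq\eset$, choose $t\in N_e\cap I$ using \ref{basic}(c), and let $J\seq I$ be given by Proposition \ref{key}. If $J\neq I$, apply $(*)$ to $J$, which decreases $l(g_e)$. If $J=I$, slide $e$ along $I$. By Lemma \ref{slides}(c), $I$ remains free, so this step may be repeated. To prove $(*)$, it suffices to show that the case $J=I$ occurs at most once.

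Suppose that it occurs, with $g_e=hg'$ and $h\in W_{I\sm\set t}w_I$. Put $I':=I\sm\set{w_Itw_I}$, so that $w_Ih\in W_{I'}$. For every $x\in W_{I'}$,
\[
N_{xw_Ie}\cap W_I\seq N_S(xw_Ihg')\cap W_I=N_S(xw_Ih)\seq W_{I'}.
\]
At each later step, the left side contains a reflection whose support is the new set $J$. By induction on the number of steps, all later sets $J$ therefore lie in $I'$. This proves $(*)$.

Now if $c\notin e$, choose $t\in N_e\cap M$, and apply $(*)$ to the set $J$ given by Proposition \ref{key}. This decreases $l(g_e)$, and the proposition follows by induction.
\end{proof}

\subsection{}\label{adjacent}
We can now determine the vertices of $H$.

\begin{cor}
Every vertex of $H$ is of the form $v_L$.
\end{cor}

\begin{proof}
Suppose that, for some block $M$, two distinct edges of $H$ at $v_M$ lie in one $W_M$-orbit. Slide the first until it contains $c$. Then slide the second until it contains $c$; this does not move the first, by Lemma \ref{slides}(b). The resulting edges are cosets with the same label and a common element, so they are equal. This contradicts Lemma \ref{slides}(a). Hence Lemma \ref{hull}(b) applies.
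\end{proof}

\section{Proof of the theorem and applications}\label{s6}

\subsection{Proof of Theorem \ref{main}}\label{end}
By Corollary \ref{adjacent}, some edge $e$ of $H$ has ends $v_M$ and $v_L$, for distinct blocks $M,L$. By Proposition \ref{normal}, we may assume that $c_M\in e$. Now apply the same proposition at $v_L$. Each slide which moves $e$ by $w_J$ also conjugates $M$ by $w_J$, so $c_M$ may be moved along with $e$. We may therefore assume that $e$ contains both $c_M$ and $c_L$. With $C:=P_e$, this gives
\begin{equation}\label{last}
C\seq L\cap M,\qquad c_L=xc_M,\qquad x\in W_C.
\end{equation}

The set $C$ bounds both chambers, and the elements of $C$ are the only reflections in $W_C$ which bound $c_M$. Hence $x^{-1}Cx=C$. Thus $x^{-1}$ maps $\Pi_C$ into $\pm\Pi_C$, with a sign which is constant on each irreducible component of $C$. It follows that $x$ is the product of the longest elements of certain spherical components of $C$.

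Suppose that $J$ is one of these components. Let $B$ be the union of those components of the graph $\G_S\sm(J\cup J^\perp)$ which meet $L$. We claim that $B\cap M=\eset$. Otherwise, some component $U$ meets both $L$ and $M$. Choose a positive root $\theta$ with support $J$, and define $X$ as in \ref{parity}. By Lemma \ref{parity}(c), $|X\cap D(c_M,c_L)|$ is even. By \eqref{DN}, $D(c_M,c_L)=N_S(x)$ lies in $W_C$ and contains $s_\theta$. But $U\cap C=\eset$, because $C\seq J\cup J^\perp$. So $X\cap W_C=\set{s_\theta}$ by Lemma \ref{parity}(a). This contradiction proves the claim.

The admissible twist defined by $J$ and $B$ therefore satisfies $M^\tau=M$. It also satisfies $L^\tau=w_JLw_J$; this is true even if $B=\eset$, for then $J\seq L\seq J\cup J^\perp$. The block $L^\tau$ bounds $w_Jc_L=w_Jxc_M$. So \eqref{last} holds after the twist, with one factor removed from $x$.

After finitely many such twists, $x=1$. Two distinct blocks then bound the same chamber, and their union is a clique in $P$. This contradicts the maximality of blocks. The assumption made in \ref{choice} is therefore false, and the theorem is proved.\qed

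\subsection{The isomorphism problem}\label{iso}
Call two Coxeter matrices \emph{compatible} if they are the matrices of angle-compatible Coxeter generating sets of one group. Howlett and M\"uhlherr \cite{HM} reduced the isomorphism problem to the case of isomorphisms which preserve the set of reflections. Marquis and M\"uhlherr \cite{MM} reduced that case to the angle-compatible one. Together, these reductions compute from any two Coxeter matrices a finite list of pairs of Coxeter matrices, such that the two given groups are isomorphic if and only if some pair in the list is compatible. The paper \cite{HM} is a preprint whose results are presented in \cite{Mu}. Only part (b) below depends on these reductions.

\begin{cor}
\begin{num}
\item It is decidable whether two Coxeter matrices of finite rank are compatible.
\item It is decidable whether two Coxeter matrices of finite rank define isomorphic groups.
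\end{num}
\end{cor}

\begin{proof}
The possible twists, and their effects, can be read from the Coxeter matrix. A twist replaces $m_{bj}$ by $m_{b,w_Jjw_J}$ for $b\in B$ and $j\in J$, and leaves the other entries unchanged. So only finitely many matrices are obtained from a given one by repeated twists, and they can be listed. By Theorem \ref{main}, they are exactly the matrices compatible with it, up to relabelling. This proves (a), and (b) follows by the reductions above.
\end{proof}

\subsection{Automorphism groups}\label{aut}
Let $\mc F$ be a family of subsets of $R$. Denote by $\Aut(W;\mc F)$ the group of automorphisms of $W$ which agree on each $W_K$, for $K\in\mc F$, with some inner automorphism of $W$.

\begin{cor}
The group $\Aut(W;\mc F)$ is finitely generated. In particular, $\Aut(W)$ is finitely generated.
\end{cor}

\begin{proof}
The group $W$ has finitely many conjugacy classes of finite subgroups. So, passing to a subgroup of finite index, we may assume that $\mc F$ contains all spherical subsets with at most two elements. Let $\Omega$ be the set of Coxeter generating sets which contain a conjugate of each $K\in\mc F$. They are angle-compatible with $R$, by Lemma \ref{rank}(b). Join two of them if they differ by an elementary twist. The resulting graph is locally finite, and it is connected by Theorem \ref{main} and the remark following it.

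The group $\Aut(W;\mc F)$ acts on $\Omega$ with finite stabilizers. For each $S\in\Omega$, choose conjugations $K\to S$ for all $K\in\mc F$. Up to relabelling, there are finitely many possibilities for the Coxeter matrix of $S$ together with these maps. Two sets with the same data lie in the same orbit. The action thus has finitely many orbits, and finite generation follows.
\end{proof}

\subsection{Weyl groups and Artin groups}\label{weyl}
For Weyl groups of Kac--Moody algebras, the condition on angles is automatic.

\begin{cor}
Suppose that $m_{rr'}\in\set{2,3,4,6,\infty}$ for all distinct $r,r'\in R$.
\begin{num}
\item Every Coxeter generating set of $W$ contained in $T$ is obtained from $R$ by elementary twists.
\item Suppose that there is an isomorphism from the Artin group of $(W,R)$ to that of $(W',R')$ which maps the set of conjugates of standard generators onto the corresponding set. Then the two Coxeter matrices are related by elementary twists.
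\end{num}
\end{cor}

\begin{proof}
Let $S\seq T$ be a Coxeter generating set. By \ref{basic}(a) and Lemma \ref{rank}(a), a spherical pair in $S$ generates an $R$-parabolic subgroup of rank two. In a dihedral group of order $4$, $6$, $8$ or $12$, every generating pair of reflections is conjugate to the standard pair. So $S$ is angle-compatible with $R$, and (a) follows from Theorem \ref{main}. An isomorphism as in (b) induces an isomorphism $W\to W'$ which preserves reflections, so (b) follows from (a).
\end{proof}

\end{document}
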